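\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{roadmap}{Roadmap}
\numberwithin{equation}{section}

\title{Bi-Lipschitz embeddings of intrinsic $C^{1,\omega}$ Heisenberg surfaces into $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much horizontal regularity guarantees that a surface in the first Heisenberg group locally admits a bi-Lipschitz embedding into a Euclidean space. Consider the non-critical level sets of functions whose horizontal gradient has modulus of continuity $\omega$. If
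$$\int_0^1\omega(r)^2\,\frac{dr}{r}<\infty,$$
then all of them locally embed into $\R^4$ with an absolute constant. If the integral diverges, then one of them fails to embed locally even into Hilbert space. The dimension $4$ is optimal.

The embedding theorem also applies to intrinsic $C^{1,\alpha}$ graphs, which can be Euclidean fractals and need not be locally bi-Lipschitz equivalent to a vertical plane.
\end{abstract}

\maketitle

\section{Introduction}

Deciding which metric spaces admit a bi-Lipschitz embedding into a Euclidean space is a basic problem of metric geometry. Such a space must be doubling, and Assouad \cite{As} proved that doubling is sufficient once the metric is raised to a power smaller than $1$. It is not sufficient for the original metric. The standard counterexamples are the Heisenberg group $\He$, see \cite{Se}, and the spaces of Laakso \cite{La,LP}. According to a recent preprint \cite{OA}, even a doubling subset of Hilbert space can fail to embed in finite dimensions. From now on, all embeddings are understood to be bi-Lipschitz.

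Since $\He$ does not embed, Chousionis, Li, Vellis and Zimmerman \cite{CLVZ} asked which of its subsets, and in particular which of its submanifolds, do. They proved that a Euclidean $C^{1,1}$ surface embeds into $\R^4$ near each non-characteristic point, with an absolute constant. They also found a compact porous subset of $\He$ which does not embed into $\ell_2$. The positive result is obtained by straightening the foliation of the surface by horizontal curves. This identifies the surface with a piece of the vertical plane $\R\times(\R,|\cdot|^{1/2})$. By the work of Cole and Pauls \cite{CP} and of Bigolin and Vittone \cite{BV}, such an identification also exists for non-characteristic Euclidean $C^1$ surfaces.

The surfaces on which geometric measure theory in $\He$ is built are much rougher. They are the $\He$-regular surfaces and the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano \cite{FSSC,FSSC2}. Their Euclidean dimension can exceed $2$ \cite{KSC}, even when the defining function has a H\"older continuous horizontal gradient \cite{MM}. More seriously, their horizontal curves can branch and merge, so there may be no foliation to straighten. Indeed, an example from \cite{BV} has a H\"older continuous horizontal normal and is not locally bi-Lipschitz equivalent to the vertical plane. Di Donato, F\"assler and Orponen \cite{DFO} proved that surfaces with H\"older continuous horizontal normal can be covered, up to a null set, by countably many bi-Lipschitz images of subsets of the vertical plane. This does not provide an embedding of any open piece.

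In this paper we find the exact regularity threshold for the embedding problem. A \emph{modulus} is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$. A \emph{$C^{1,\omega}_H$ surface} is locally the zero set of a function whose horizontal gradient does not vanish and has modulus of continuity $O(\omega)$, see Definition \ref{def:surface}. Subsets of $\He$ always carry the restriction of the Kor\'anyi metric $d$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following are equivalent for every modulus $\omega$.
\begin{enumerate}
\item[(i)] $\omega$ satisfies the square Dini condition
\begin{equation}\label{dini}
\int_0^1\omega(r)^2\,\frac{dr}{r}<\infty.
\end{equation}
\item[(ii)] Every point of every $C^{1,\omega}_H$ surface has a neighborhood in the surface which admits a $C$-bi-Lipschitz embedding into $\R^4$.
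\item[(iii)] Every point of every $C^{1,\omega}_H$ surface has a neighborhood in the surface which embeds into $\ell_2$.
\end{enumerate}
\end{theorem}

Some comments are in order. All H\"older moduli satisfy \eqref{dini}, and a modulus equal to $(\log\frac1r)^{-a}$ near $0$ satisfies it exactly when $a>\frac12$. The case $\omega(r)=r$ already contains the theorem on non-characteristic $C^{1,1}$ surfaces from \cite{CLVZ}. The dimension cannot be lowered, because the vertical plane does not embed into $\R^3$, see \cite[Section 1]{CLVZ}, and by rescaling neither does any open piece of it. Finally, under \eqref{dini} every compact subset of a $C^{1,\omega}_H$ surface embeds into some $\R^n$, see Lemma \ref{glue}.

The embedding comes from a more general statement, in which extra regularity is only required in the vertical direction. The definitions can be found in Section \ref{sec:graphs}.

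\begin{theorem}\label{graph}
Let $\phi:\R^2\to\R$ be $L$-intrinsic Lipschitz, with intrinsic graph $\Sigma$. Let $\omega$ be a modulus satisfying \eqref{dini}, and assume that
\begin{equation}\label{vertical}
|\phi(y,t)-\phi(y,t')|\le r\,\omega(r)\qquad\text{whenever }0<r\le1\text{ and }|t-t'|\le r^2.
\end{equation}
Then there exist $r_0>0$ and $F:\Sigma\to\R^4$ such that
$$C_L^{-1}d(p,q)\le|F(p)-F(q)|\le C_L\,d(p,q)\qquad\text{for }p,q\in\Sigma\text{ with }d(p,q)\le r_0.$$
The constant $C_L$ depends only on $L$.
\end{theorem}

\begin{corollary}\label{normal}
Let $\phi$ be intrinsic Lipschitz and intrinsically $C^1$. Assume that
$$|\nabla^\phi\phi(y,t)-\nabla^\phi\phi(y,t')|\le\sigma(|t-t'|^{1/2})$$
for a modulus $\sigma$ with $\int_0^1\sigma(r)\frac{dr}{r}<\infty$. Then the conclusion of Theorem \ref{graph} holds. In particular, it holds for every intrinsic Lipschitz function which is intrinsically $C^{1,\alpha}$, $\alpha>0$, in the sense of \cite{CFO,CLZ}.
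\end{corollary}

The proof of Theorem \ref{graph} has two steps. Condition \eqref{vertical} implies that two horizontal curves at distance $h$ stay roughly parallel for a length $h/\omega(h)$. Long thin regions of this kind are also central in the work of Naor and Young \cite{NY}. In the first step we send each vertical line to a snowflake curve in $\R^3$, in such a way that its shape at scale $h$ changes only over this length. Producing a snowflake by repeated normal perturbations is a familiar idea, compare \cite{As,DT1}. The difficulty here is that the horizontal flow compresses and stretches vertical lines without bound, so the number of oscillations has to change while the curve stays embedded.

The speeds of these deformations are square summable over the scales, but need not be summable. In the second step we use the fourth dimension to make each deformation orthogonal to the current horizontal velocity. This use of orthogonality goes back to Nash \cite{Na}; see \cite{Ta} for an application to snowflakes of $\He$. It is also the reason for the square summability conditions in the parametrization theorems of Toro \cite{To} and of David and Toro \cite{DT2}.

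For the necessity of \eqref{dini} we use a set of Laakso type. Such subsets of $\He$ and of jet spaces were constructed by Li \cite{Li}, in \cite{CLVZ}, and by Gartland \cite{Ga}. Our task is to fit one inside a surface with a prescribed modulus.

We note that Theorem \ref{main} characterizes regularity classes and not individual surfaces. We do not claim that the Dini condition in Corollary \ref{normal} is optimal.

\begin{roadmap}
Section \ref{sec:prelim} contains the background and reduces Corollary \ref{normal} and the implication (i)$\Rightarrow$(ii) to Theorem \ref{graph}. The moving snowflakes are constructed in Section \ref{sec:snow}, and Theorem \ref{graph} is proved in Section \ref{sec:proof}. In Section \ref{sec:sharp} we prove (iii)$\Rightarrow$(i). Since (ii)$\Rightarrow$(iii) is trivial, this completes the proof of Theorem \ref{main}.
\end{roadmap}

\section{Preliminaries}\label{sec:prelim}

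Unless stated otherwise, the constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ are absolute. Matrices carry the operator norm, and $\D$ is the closed unit disc in $\R^2$.

\subsection{The Heisenberg group}
The group $\He$ is $\R^3$ with the product
$$(x,y,t)\cdot(x',y',t')=\big(x+x',\,y+y',\,t+t'+\tfrac12(xy'-x'y)\big).$$
Its metric is $d(p,q)=\|p^{-1}q\|$, where $\|(x,y,t)\|=((x^2+y^2)^2+16t^2)^{1/4}$. Left translations and rotations about the $t$-axis are isometries. We write $\pi(x,y,t)=(x,y)$ and
$$X=\partial_x-\tfrac y2\partial_t,\qquad Y=\partial_y+\tfrac x2\partial_t,\qquad\nabla_Hu=(Xu,Yu).$$
The distance $d(p,q)$ is comparable to the least length of a horizontal curve from $p$ to $q$. We will often use that $\omega(r)/r$ is nonincreasing for every modulus $\omega$.

\begin{definition}\label{def:surface}
Let $U\subset\He$ be open. A continuous function $u$ belongs to $C^{1,\omega}_H(U)$ if $\nabla_Hu$ exists and satisfies $|\nabla_Hu(p)-\nabla_Hu(q)|\le M\omega(d(p,q))$ on $U$ for some $M$. A set $S$ is a \emph{$C^{1,\omega}_H$ surface} if each of its points has a neighborhood $U$ such that $S\cap U=\{u=0\}$ for some $u\in C^{1,\omega}_H(U)$ with $\nabla_Hu\ne0$.
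\end{definition}

Integration along a short horizontal curve gives, locally in $U$,
\begin{equation}\label{taylor}
|u(q)-u(p)-\nabla_Hu(p)\cdot\pi(p^{-1}q)|\lesssim M\,d(p,q)\,\omega(d(p,q)).
\end{equation}

\subsection{Intrinsic graphs}\label{sec:graphs}
The \emph{intrinsic graph} of $\phi:\R^2\to\R$ is the image $\Sigma$ of the injective map
$$\Phi(y,t)=(0,y,t)\cdot(\phi(y,t),0,0).$$
For $w=(y,t)$ and $w'=(y',t')$ one computes
$$\Phi(w)^{-1}\Phi(w')=\big(0,\,y'-y,\,t'-t-\phi(w)(y'-y)\big)\cdot\big(\phi(w')-\phi(w),0,0\big).$$
Consequently,
\begin{equation}\label{dist}
d(\Phi(w),\Phi(w'))\sim|\phi(w')-\phi(w)|+|y'-y|+|t'-t-\phi(w)(y'-y)|^{1/2}.
\end{equation}
We call $\phi$ \emph{$L$-intrinsic Lipschitz} if the first term on the right is always at most $L$ times the sum of the other two. Up to the value of $L$, this is the definition from \cite{FSSC2}.

Such a $\phi$ is continuous and grows at most linearly. By Peano's theorem, every point lies on a \emph{characteristic}, that is, on the graph of a solution $g:\R\to\R$ of $g'(y)=\phi(y,g(y))$. The characteristic need not be unique. Differentiation along characteristics is given by
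$$D=D^\phi=\partial_y+\phi\,\partial_t.$$

\begin{lemma}\label{chardist}
Let $\phi$ be $L$-intrinsic Lipschitz and let $g$ be a characteristic through $w=(y,t)$. Then for every $w'=(y',t')$, with constants depending only on $L$,
$$d(\Phi(w),\Phi(w'))\sim|y'-y|+|t'-g(y')|^{1/2}.$$
\end{lemma}

\begin{proof}
Let $r=|y'-y|$ and $M=\max_{|s-y|\le r}|g'(s)-g'(y)|$. The Lipschitz condition gives $M\le L(r+\sqrt{Mr})$, so $M\le(2L+L^2)r$. Hence $|g(y')-t-\phi(w)(y'-y)|\le(2L+L^2)r^2$, and the claim follows from \eqref{dist}.
\end{proof}

The next lemma and Theorem \ref{graph} give the implication (i)$\Rightarrow$(ii) in Theorem \ref{main}.

\begin{lemma}\label{local}
Every point of a $C^{1,\omega}_H$ surface has a neighborhood in the surface which is isometric to a subset of a $1$-intrinsic Lipschitz graph satisfying \eqref{vertical} with a constant multiple of $\omega$.
\end{lemma}

\begin{proof}
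After applying an isometry and multiplying the defining function $u$ by a constant, we may assume that the point is $0$ and that $\nabla_Hu(0)=(1,0)$. Let $\chi$ be a smooth cutoff which equals $1$ on $B(0,r)$, is supported in $B(0,2r)$ and has $|\nabla_H\chi|\lesssim1/r$. Put $\tilde u=x+\chi\,(u-x)$. For small $r$ we have $\tilde u\in C^{1,\omega}_H(\He)$, and \eqref{taylor} shows that $\tilde u-x$ is $\frac1{10}$-Lipschitz. Thus $X\tilde u\ge\frac9{10}$, and $\{\tilde u=0\}$ is the intrinsic graph of a function $\phi:\R^2\to\R$.

For $p=\Phi(w)$ and $q=\Phi(w')$ we get
$$10\,|\phi(w')-\phi(w)|\le d(p,q)\le|\phi(w')-\phi(w)|+|y'-y|+2|t'-t-\phi(w)(y'-y)|^{1/2}.$$
So $\phi$ is $1$-intrinsic Lipschitz. If $y=y'$, then $d(p,q)\le3|t-t'|^{1/2}$, and the left side of \eqref{taylor} for $\tilde u$ equals $X\tilde u(p)\,|\phi(w')-\phi(w)|$. This gives \eqref{vertical}.
\end{proof}

If $\phi$ is intrinsically $C^1$, with intrinsic gradient $\nabla^\phi\phi$, then every characteristic is $C^2$ and satisfies $g''(y)=\nabla^\phi\phi(y,g(y))$; see \cite[Lemma 4.5]{CFO} and \cite[Lemma 3.1]{CLZ}. This is all we need about such functions. The comparison of two characteristics in the next proof is the one used for H\"older moduli in \cite[Section 4]{CFO} and \cite[Proposition 3.2]{CLZ}.

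\begin{proof}[Proof of Corollary \ref{normal}, assuming Theorem \ref{graph}]
Let $0<t'-t\le r^2$. Take characteristics $g_1,g_2$ through $(y,t)$ and $(y,t')$, and put $f=g_2-g_1$. Then $|f''|\le\sigma(r)$ wherever $0\le f\le r^2$.

Suppose that $f'(y)^2>2r^2\sigma(r)$, and move from $y$ in the direction in which $f$ decreases. As long as $f$ is nonnegative and decreasing, $(f')^2\ge f'(y)^2-2r^2\sigma(r)>0$. So $f$ reaches $0$ with $f'\ne0$. This is impossible, since characteristics through the same point have the same slope. Hence \eqref{vertical} holds with $\omega=\sqrt{2\sigma}$.
\end{proof}

\subsection{Extension and gluing}
We need the Whitney extension theorem of \cite[Theorem 6.8]{FSSC} with control on the modulus.

\begin{lemma}\label{whitney}
Let $K\subset\He$ be compact. Suppose that $a:K\to\R^2$ satisfies
$$|a(p)-a(q)|\lesssim\omega(d(p,q)),\qquad|a(p)\cdot\pi(p^{-1}q)|\lesssim d(p,q)\,\omega(d(p,q)).$$
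Then there is $u\in C^{1,\omega}_H(\He)$ with $u=0$ and $\nabla_Hu=a$ on $K$.
\end{lemma}

\begin{proof}
Let $T_p(q)=a(p)\cdot\pi(p^{-1}q)$. Let $\{\varphi_i\}$ be a smooth Whitney partition of unity on $\He\setminus K$. The supports have bounded overlap and diameters $\lesssim$ their distances to $K$, and $|\nabla_H^j\varphi_i|\lesssim\dist(\cdot,K)^{-j}$ for $j=1,2$. Choose $p_i\in K$ closest to the support of $\varphi_i$. Put $u=\sum\varphi_iT_{p_i}$ off $K$ and $u=0$ on $K$.

Let $q\notin K$, let $p\in K$ be a closest point, and let $\delta=d(p,q)$. Near $q$, the relevant indices $i$ satisfy $|T_{p_i}-T_p|\lesssim\delta\omega(\delta)$ and $|\nabla_H(T_{p_i}-T_p)|\lesssim\omega(\delta)$. Therefore
$$|u(q)-T_p(q)|\lesssim\delta\omega(\delta),\qquad|\nabla_Hu(q)-a(p)|\lesssim\omega(\delta),\qquad|\nabla_H^2u(q)|\lesssim\omega(\delta)/\delta.$$
The first estimate and the hypotheses give $\nabla_Hu=a$ on $K$. The bound $|\nabla_Hu(q)-\nabla_Hu(q')|\lesssim\omega(d(q,q'))$ follows from the third estimate when $d(q,q')$ is less than a small multiple of $\delta$. Otherwise it follows from the second estimate and the hypotheses.
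\end{proof}

\begin{lemma}\label{glue}
Let $K\subset\He$ be compact. If every point of $K$ has a neighborhood in $K$ which embeds into $\ell_2$, then so does $K$. The same holds for embeddings into finite dimensional Euclidean spaces.
\end{lemma}

\begin{proof}
Cover $K$ by balls $B(p_i,r_i)$, $1\le i\le n$, such that $K\cap B(p_i,4r_i)$ has an embedding $F_i$. Let $\chi_i$ be Lipschitz, equal to $1$ on $B(p_i,2r_i)$ and equal to $0$ off $B(p_i,3r_i)$. Consider $p\mapsto(p,\chi_1F_1(p),\dots,\chi_nF_n(p))$, with the first entry in Euclidean $\R^3$. This map is Lipschitz on $K$. The lower bound comes from one of the $F_i$ for pairs at distance less than $\min r_i$, and from the first entry and compactness for all other pairs.
\end{proof}

\section{Moving snowflakes in $\R^3$}\label{sec:snow}

In this section and the next, $\phi:\R^2\to\R$ is continuous, $h_k=h_0A^{-k}$, and $(\beta_k)_{k\ge0}$ is a sequence of positive numbers such that
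\begin{equation}\label{scales}
\tfrac12\beta_k\le\beta_{k+1}\le\beta_k,\qquad|\phi(y,t)-\phi(y,t')|\le\beta_kh_k\quad\text{for }|t-t'|\le h_k^2.
\end{equation}
Our aim is the following proposition, which also fixes $A$.

\begin{proposition}\label{snow}
There are absolute constants $A\ge20$ and $C_0\ge1$ with the following property. If \eqref{scales} holds, then there exist $C^1$ maps $\Delta_k:\R^2\to\R^3$, $k\ge1$, such that
\begin{equation}\label{Delta}
|\Delta_k|\le C_0h_k,\qquad|\partial_t\Delta_k|\le C_0/h_k,\qquad|D\Delta_k|\le C_0\beta_k,
\end{equation}
and such that $U=\sum_{k\ge1}\Delta_k$ satisfies
\begin{equation}\label{Ulower}
|U(y,t)-U(y,t')|\ge\frac{|t-t'|^{1/2}}{16A}\qquad\text{for }|t-t'|^{1/2}\le\frac{h_0}{16A}.
\end{equation}
\end{proposition}

We first construct a periodic plane curve into which one more period can be inserted continuously, without ever creating a short loop.

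\begin{lemma}\label{loop}
There exist $P,T_0,c_1>0$, a $P$-periodic curve $\zeta$, a smooth family $(\Gamma_s)_{s\in\R}$ of unit speed curves $\R\to\D$, and a smooth function $m:\R\to\R$ such that:
\begin{enumerate}
\item $\Gamma_0=\zeta$, $\Gamma_{s+1}=\Gamma_s$, $m(0)=0$ and $m(s+1)=m(s)+P$;
\item $\Gamma_s(\tau)=\zeta(\tau)$ for $\tau\le0$, and $\Gamma_s(\tau)=\zeta(\tau-m(s))$ for $\tau\ge T_0$;
\item $|\Gamma_s(\tau)-\Gamma_s(\tau')|\ge\min\{\frac9{10}|\tau-\tau'|,c_1\}$ for $|\tau-\tau'|\le40$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the relative Whitney--Graustein theorem, see \cite{Sm}: two smooth immersions $[0,1]\to\R^2$ which agree near the endpoints and have the same total turning are joined by a smooth family of immersions which is fixed near the endpoints.

Let $\gamma_0$ be a $1$-periodic immersion tracing a figure eight. Its total turning over a period is zero. Let $\kappa$ be an increasing diffeomorphism of $\R$ with $\kappa(\tau)=\tau$ for $\tau\le\frac14$ and $\kappa(\tau)=\tau+1$ for $\tau\ge\frac34$. The theorem joins $\gamma_0$ to $\gamma_1=\gamma_0\circ\kappa$ through immersions $\gamma_s$, $0\le s\le1$, which agree with $\gamma_0$ outside $[0,1]$. We may assume that the family is constant for $s$ near $0$ and near $1$, and that $|\gamma_s|\le\frac12$.

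By compactness there are $\tau_0>0$ and $c\in(0,\frac12)$ such that, on every interval of length $\tau_0$, each $\gamma_s$ is injective, has length at most $1$, and has a coordinate which oscillates by at least $c$. Consider the diffeomorphism $\Xi(a,b)=(\tilde a,\tilde b)$ of $\R^2$, where
$$\tilde a=a+\tfrac c4\sin(nb),\qquad\tilde b=b+\tfrac c4\sin(n\tilde a).$$
If $b$ oscillates by at least $c$ on such an arc, then the variation of $\tilde a$ is at least $c\lfloor nc/2\pi\rfloor-1$. If $a$ does, then $\tilde a$ oscillates by at least $c/2$, and the variation of $\tilde b$ is at least $c\lfloor nc/4\pi\rfloor-1$. So for large $n$, the image of each such arc has length greater than $40$.

Let $\Gamma_s$ be the arclength parametrization of $\Xi\circ\gamma_s$, with arclength measured from $\tau=0$. Then $\Gamma_0=\Gamma_1$, and we call this curve $\zeta$. Let $P$ be the length of $\Xi\circ\gamma_0|_{[0,1]}$, and let $P+m(s)$ be the length of $\Xi\circ\gamma_s|_{[0,1]}$. Then $m(0)=0$ and $m(1)=P$. We extend $\Gamma_s$ and $m$ to all $s$ by (1), and (2) holds for large $T_0$. Each $\Gamma_s$ is injective on closed intervals of length $40$. Hence (3) follows from a uniform curvature bound when $|\tau-\tau'|$ is small, and from compactness and periodicity otherwise.
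\end{proof}

We fix these objects once and for all, so constants depending on them are absolute. Next we transport $\zeta$ along a flow, inserting or removing periods to keep its speed near $1$.

\begin{lemma}\label{pattern}
There is an absolute constant $c_2>0$ with the following property. Let $\psi:\R^2\to\R$ be continuous, with $|\psi(y,t)-\psi(y,t')|\le c_2$ for $|t-t'|\le1$. Then there is $z:\R^2\to\D$ such that $z$ and $\partial_tz$ are $C^1$ and
\begin{gather}
\tfrac12\le|\partial_tz|\le2,\qquad|\partial_t^2z|+|D^\psi z|+|D^\psi\partial_tz|\lesssim1,\label{z1}\\
|z(y,t)-z(y,t')|\ge\min\{\tfrac12|t-t'|,c_1\}\qquad\text{for }|t-t'|\le20.\label{z2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\bar\psi$ be the convolution of $\psi$ in $t$ with a fixed smooth probability density supported in $[-1,1]$. Then $|\bar\psi-\psi|+|\partial_t\bar\psi|+|\partial_t^2\bar\psi|\lesssim c_2$. For $n\in\Z$, let $\Theta_n(y,t)$ be the height at which the trajectory of $D^{\bar\psi}$ through $(y,t)$ meets the line $\{y=n\}$. The functions $\Theta_n$ and $\partial_t\Theta_n$ are $C^1$, and
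$$D^{\bar\psi}\Theta_n=0,\qquad D^{\bar\psi}\partial_t\Theta_n=-\partial_t\bar\psi\,\partial_t\Theta_n.$$
If $c_2$ is small, Gr\"onwall's inequality gives, for $|y-n|\le1$,
\begin{equation}\label{Theta}
|\partial_t\Theta_n-1|\le\tfrac1{100},\qquad|\partial_t^2\Theta_n|+|D^\psi\Theta_n|+|D^\psi\partial_t\Theta_n|\le1.
\end{equation}

Fix $n$. We have $\Theta_{n+1}=G\circ\Theta_n$, where $G=\Theta_{n+1}(n,\cdot)$ satisfies $|G'-1|\le\frac1{100}$ and $|G''|\le1$. We deform $\zeta$ into $\zeta\circ G$ in two stages.

Let $T\ge4T_0+200$ be a multiple of $P$. Choose integers $\nu_i$ with $|G(iT)-iT-\nu_iP|\le P$, and put $j_i=\nu_{i+1}-\nu_i$. Then $|j_i|P\le T/100+2P$. Since $m(s)-Ps$ is bounded, we can fix $T$, independently of $G$, so that $|m(s)|\le T/50$ whenever $|s|\le|j_i|$.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,\frac14]$, $\chi=1$ on $[\frac34,\infty)$ and $0\le\chi'\le3$. For $0\le\lambda\le1$ and $iT-T/4\le\theta\le(i+1)T$, define
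$$Z^1(\lambda,\theta)=\Gamma_{\lambda j_i}\big(\theta-iT+m(\lambda j_i)\,\chi(\theta/T-i)\big).$$
By Lemma \ref{loop}(2), this equals $\zeta(\theta)$ on the initial and final subintervals of length $T/4$. So the definitions for different $i$ agree on the overlaps. We have $Z^1(0,\cdot)=\zeta$ and $Z^1(1,\cdot)=\zeta\circ G_1$, where
$$G_1(\theta)=\theta+\nu_iP+j_iP\,\chi(\theta/T-i)\qquad\text{on }[iT,(i+1)T].$$
The function $G_1$ is smooth, $|G_1'-1|\le\frac3{50}$ and $|G_1-G|\lesssim1$. The second stage is
$$Z^2(\lambda,\theta)=\zeta\big((1-\lambda)G_1(\theta)+\lambda G(\theta)\big).$$

Concatenate the two stages, using a fixed smooth change of the parameter $\lambda$ which is constant near the ends of each stage. We obtain a map $Z_n:[0,1]\times\R\to\D$ whose first and second derivatives are $O(1)$. It equals $\zeta$ for $\lambda$ near $0$ and $\zeta\circ G$ for $\lambda$ near $1$. On every interval of length $50$, the curve $Z_n(\lambda,\cdot)$ traces one of the curves $\Gamma_s$ with speed within $\frac3{50}$ of $1$.

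Set $z(y,t)=Z_n(y-n,\Theta_n(y,t))$ for $n\le y\le n+1$. Near the line $\{y=n\}$ we have $z=\zeta\circ\Theta_n$ on both sides, so $z$ and $\partial_tz$ are $C^1$. Locally, $z(y,\cdot)$ traces a curve $\Gamma_s$ with speed in $[\frac9{10},\frac{11}{10}]$. Now \eqref{z1} follows from \eqref{Theta} and the chain rule, and \eqref{z2} follows from Lemma \ref{loop}(3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{snow}]
For $k\ge1$ let
$$\mu_k=\frac{h_{k-1}h_k}{20}=\frac{A}{20}h_k^2,\qquad\lambda_k=\frac{c_2h_k}{2\beta_k}.$$
By \eqref{scales}, $\phi$ oscillates by at most $2\mu_k\beta_k/h_k$ on vertical segments of length $\mu_k$. So Lemma \ref{pattern} applies to $\psi(y,t)=\lambda_k\mu_k^{-1}\phi(\lambda_ky,\mu_kt)$. Let $z$ be the resulting map, and put $z_k(y,t)=z(y/\lambda_k,t/\mu_k)$. Write $\mu_k\partial_tz_k=s_kn_k$, with $|n_k|=1$ and $s_k\in[\frac12,2]$. By \eqref{z1}, with constants independent of $A$,
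\begin{equation}\label{zk}
|\partial_tn_k|\lesssim1/\mu_k,\qquad|Dz_k|+|Dn_k|\lesssim\beta_k/h_k.
\end{equation}

Let $e_1=(1,0,0)$, and let $Q_k\in SO(3)$ have columns $(0,n_k)$, $(0,n_k^\perp)$, $e_1$. Starting from $O_0=I$ and $V_0=(t/h_0)e_1$, define
$$\Delta_{k+1}=\frac{h_k}{20}\,O_k(0,z_{k+1}),\qquad V_{k+1}=V_k+\Delta_{k+1},\qquad O_{k+1}=O_kQ_{k+1}.$$
We claim that if $A$ is large, then for every $k\ge0$,
\begin{gather}
|\partial_tO_k|\le\frac1{100h_k^2},\qquad|h_k\partial_tV_k-s_kO_ke_1|\le\frac1{100},\label{tube1}\\
|V_k(y,t)-V_k(y,t')|\ge h_k/3\qquad\text{for }|t-t'|\ge h_k^2.\label{tube2}
\end{gather}
This is clear for $k=0$, with $s_0=1$. Assume it for $k$. Then
$$h_{k+1}^2|\partial_tO_{k+1}|\le h_{k+1}^2\big(|\partial_tO_k|+|\partial_tQ_{k+1}|\big)\lesssim1/A,$$
and
$$|h_{k+1}\partial_tV_{k+1}-s_{k+1}O_{k+1}e_1|=h_{k+1}\Big|\partial_tV_k+\frac{h_k}{20}(\partial_tO_k)(0,z_{k+1})\Big|\le\frac3A.$$
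This proves \eqref{tube1} for $k+1$.

For \eqref{tube2}, fix $y$, omit it from the notation, and let $\tau=t'-t\ge h_{k+1}^2$. If $\tau\ge h_k^2$, then
$$|V_{k+1}(t')-V_{k+1}(t)|\ge h_k/3-h_k/10\ge h_{k+1}/3.$$
If $\tau<h_k^2$, then \eqref{tube1} gives
$$O_k(t)^{-1}\big(V_{k+1}(t')-V_{k+1}(t)\big)=\Big(\frac1{h_k}\int_t^{t'}s_k,\ \frac{h_k}{20}\big(z_{k+1}(t')-z_{k+1}(t)\big)\Big)+\mathcal E,$$
with $|\mathcal E|\le\tau/(25h_k)$. When $\tau\ge h_kh_{k+1}$, the first coordinate is at least $(\frac12-\frac1{25})\tau/h_k\ge h_{k+1}/3$. When $\tau\le h_kh_{k+1}=20\mu_{k+1}$, we use \eqref{z2}. The last two coordinates then have norm at least
$$\min\Big\{\frac{\tau}{2h_{k+1}},\frac{c_1Ah_{k+1}}{20}\Big\}-\frac{h_{k+1}}{25}\ge\frac{h_{k+1}}3,$$
provided that $A\ge10/c_1$. The claim is proved, and we fix $A$.

The first two bounds in \eqref{Delta} follow from the definition and \eqref{tube1}. By \eqref{zk} and \eqref{scales}, $|DO_k|\lesssim\sum_{j\le k}\beta_j/h_j\lesssim\beta_k/h_k$, and this gives the third.

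Finally, $V=V_0+U$ satisfies $|V-V_k|\le h_k/10$. Let $0<\delta=|t-t'|^{1/2}\le h_0/(16A)$, and take the least $k$ with $h_k\le\delta$. By \eqref{tube2},
$$|V(y,t)-V(y,t')|\ge\big(\tfrac13-\tfrac15\big)h_k\ge\frac{\delta}{8A}.$$
The increment of $V_0$ is $\delta^2/h_0\le\delta/(16A)$, and \eqref{Ulower} follows.
\end{proof}

\section{Proof of Theorem \ref{graph}}\label{sec:proof}

If $\sum\beta_k$ were finite, the map $(y,U)$ would already be the required embedding. Since we only control $\sum\beta_k^2$, we will rotate each $\Delta_k$ in $\R^4$ before adding it.

Let $\eta\in(0,\frac12)$ be a small absolute constant, to be fixed at the end. All other constants in this section are independent of $\eta$. For $h_0\le1$, the sequence
$$\beta_k=\max_{0\le j\le k}2^{j-k}\omega(h_j)$$
satisfies \eqref{scales}, by \eqref{vertical}. Moreover $\sum\beta_k^2\lesssim\int_0^{Ah_0}\omega(r)^2\frac{dr}r$. By \eqref{dini} we can choose $h_0$ so that
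\begin{equation}\label{small}
\sum_{k\ge0}\beta_k^2\le\eta^4.
\end{equation}
Let $\Delta_k$ be given by Proposition \ref{snow}. We write $\R^4=\R e_0\oplus\R^3$ and regard $\Delta_k$ as a map into $e_0^\perp$.

\subsection{The construction}
Put
$$\ell_k=\frac{\eta h_k}{\beta_k},\qquad\phi_k(y,t)=\frac1{h_k^2}\int_0^{h_k^2}\phi(y,t+\tau)\,d\tau,\qquad D_k=\partial_y+\phi_k\partial_t.$$
By \eqref{scales} and \eqref{small},
\begin{equation}\label{phik}
|\phi-\phi_k|\le\beta_kh_k,\qquad|\partial_t\phi_k|\le\frac\eta{\ell_k},\qquad\frac{h_k}{\ell_k}\le\eta,\qquad\ell_{k+1}\le\frac2A\ell_k.
\end{equation}
The flow $\Psi_k^s$ of $D_k$ is $C^1$ and maps vertical lines to vertical lines. For $|s|\le\ell_k$ and every $C^1$ map $f$,
\begin{equation}\label{J}
\partial_t(f\circ\Psi_k^s)=J_k^s\,(\partial_tf)\circ\Psi_k^s,\qquad\text{where }\tfrac12\le J_k^s\le2.
\end{equation}

We define $C^1$ maps $F_k:\R^2\to\R^4$ and $R_k:\R^2\to SO(4)$ such that, with
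$$v_k=D_kF_k,\qquad u_k=v_k/|v_k|,$$
we have $R_ke_0=u_k$. Start with $F_0=ye_0$ and $R_0=I$. Given $F_k$ and $R_k$, let
$$f_{k+1}=F_k+R_k\Delta_{k+1},\qquad F_{k+1}=\frac1{2\ell_{k+1}}\int_{-\ell_{k+1}}^{\ell_{k+1}}f_{k+1}\circ\Psi_{k+1}^s\,ds.$$
Writing $f,\ell,\Psi$ for $f_{k+1},\ell_{k+1},\Psi_{k+1}$, we have
\begin{equation}\label{secant}
v_{k+1}=\frac{f\circ\Psi^{\ell}-f\circ\Psi^{-\ell}}{2\ell}=\frac1{2\ell}\int_{-\ell}^{\ell}(D_{k+1}f)\circ\Psi^s\,ds.
\end{equation}
In particular $v_{k+1}$ is $C^1$. Finally, let $R_{k+1}=\mathcal R(u_k,u_{k+1})R_k$. Here $\mathcal R(u,u')$ is the rotation which takes $u$ to $u'$ and fixes the orthogonal complement of their span. It depends smoothly on the unit vectors $u,u'$ as long as $u'\ne-u$.

\begin{lemma}\label{induction}
Let $K=8C_0$. There are absolute constants $K_1,K_2$ such that, for small $\eta$, the construction is well defined and for all $k\ge0$,
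\begin{gather}
|\partial_tF_k|\le\frac K{h_k},\qquad|\partial_tv_k|\le\frac K{h_k\ell_k},\qquad|D_kv_k|\le\frac{20K\beta_k}{\ell_k},\label{Ha}\\
|\langle\partial_tF_k,u_k\rangle|\le\frac{K_1\beta_k}{\eta h_k},\qquad\big||v_k|-1\big|\le\frac{K_2}\eta\sum_{j<k}\beta_j^2\le\frac12.\label{Hb}
\end{gather}
Moreover, with $E_{k+1}=F_{k+1}-f_{k+1}$,
\begin{equation}\label{Hc}
|v_{k+1}-v_k|+|R_{k+1}-R_k|\lesssim\beta_k,\qquad|E_{k+1}|\lesssim\eta h_{k+1},\qquad|\partial_tE_{k+1}|\lesssim\frac1{h_{k+1}}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{Ha} and \eqref{Hb} are trivial for $k=0$. Assume that they hold up to $k$. The implicit constants below do not depend on $K_1$ or $K_2$ until these have been chosen.

For $j\le k$ we have $|\phi_{k+1}-\phi_j|\le2\beta_jh_j$, and hence
\begin{equation}\label{Dv}
|D_{k+1}v_j|\le22K\beta_j/\ell_j.
\end{equation}
Differentiating the product which defines $R_k$ and summing geometric series, we get
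\begin{equation}\label{DR}
|\partial_tR_k|\lesssim\sum_{j\le k}|\partial_tv_j|\lesssim\frac1{h_k\ell_k},\qquad|D_{k+1}R_k|\lesssim\sum_{j\le k}|D_{k+1}v_j|\lesssim\frac{\beta_k}{\ell_k}.
\end{equation}
Now
\begin{align*}
\partial_tf&=\partial_tF_k+R_k\partial_t\Delta_{k+1}+(\partial_tR_k)\Delta_{k+1},\\
q:=D_{k+1}f-v_k&=(\phi_{k+1}-\phi_k)\partial_tF_k+R_kD_{k+1}\Delta_{k+1}+(D_{k+1}R_k)\Delta_{k+1}.
\end{align*}
By \eqref{DR}, the last terms in these two lines are $O(\beta_k/(\eta h_k))$ and $O(\beta_k^2/\eta)$ respectively. Also $\beta_k/\eta\le\eta$ and $|D_{k+1}\Delta_{k+1}|\le2C_0\beta_k$. So for small $\eta$,
\begin{equation}\label{size}
|\partial_tf|\le\frac K{2h_{k+1}},\qquad|q|\le3K\beta_k.
\end{equation}
The middle terms in both lines are orthogonal to $u_k=R_ke_0$. Therefore
\begin{equation}\label{orth}
|\langle\partial_tf,u_k\rangle|\le\big(K_1+O(1)\big)\frac{\beta_k}{\eta h_k},\qquad|\langle q,u_k\rangle|\le\big(2K_1+O(1)\big)\frac{\beta_k^2}\eta.
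\end{equation}

The first two bounds in \eqref{Ha} for $k+1$ follow from \eqref{size}, \eqref{J} and the first formula in \eqref{secant}. Applying $D_{k+1}$ to that formula and using \eqref{Dv} gives the third:
$$|D_{k+1}v_{k+1}|\le\frac{3K\beta_k}{\ell_{k+1}}+\frac{22K\beta_k}{\ell_k}\le\Big(6+\frac{88}A\Big)\frac{K\beta_{k+1}}{\ell_{k+1}}.$$

Fix $w$, and let $w'=\Psi^s(w)$ with $|s|\le\ell$. By \eqref{Dv}, \eqref{size} and \eqref{secant},
\begin{equation}\label{close}
|v_k(w')-v_k(w)|+|D_{k+1}f(w')-v_k(w)|+|v_{k+1}(w)-v_k(w')|\lesssim\beta_k.
\end{equation}
Thus $u_{k+1}$ and $R_{k+1}$ are well defined, and the first bound in \eqref{Hc} holds. Also $f(w')=f(w)+sv_k(w)+O(\beta_k\ell)$. Averaging over $s$ gives $|E_{k+1}|\lesssim\beta_k\ell\lesssim\eta h_{k+1}$. The bound for $\partial_tE_{k+1}$ follows from \eqref{size} and \eqref{J}.

It remains to prove \eqref{Hb} for $k+1$. By \eqref{J}, \eqref{size}, \eqref{orth} and \eqref{close},
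$$|\langle\partial_tF_{k+1},u_{k+1}\rangle|\le2\sup|\langle\partial_tf,u_k\rangle|+O\Big(\frac{\beta_k}{h_{k+1}}\Big)\le\Big(\frac{4K_1}A+O(1)\Big)\frac{\beta_{k+1}}{\eta h_{k+1}}.$$
This is the first bound in \eqref{Hb} if $K_1$ is large. We fix such a $K_1$.

By \eqref{size} and \eqref{orth}, the vector $D_{k+1}f(w')=v_k(w')+q(w')$ has norm $|v_k(w')|+O(\beta_k^2/\eta)$. By \eqref{close}, it makes an angle $O(\beta_k)$ with $u_k(w)$. So its component along $u_k(w)$ is also $|v_k(w')|+O(\beta_k^2/\eta)$. Averaging over $s$, we obtain
$$\inf|v_k|-O(\beta_k^2/\eta)\le\langle v_{k+1}(w),u_k(w)\rangle\le|v_{k+1}(w)|\le\sup|v_k|+O(\beta_k^2/\eta).$$
This gives the second bound in \eqref{Hb} with an absolute $K_2$. By \eqref{small}, that bound is at most $K_2\eta^3\le\frac12$.
\end{proof}

\subsection{The bi-Lipschitz estimate}
We have $F_j-F_{j-1}=R_{j-1}\Delta_j+E_j=O(h_j)$. So $F_j$ converges uniformly to a map $F$.

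Let $w=(y,t)$ and $w'=(y',t')$ be distinct, and let $g$ be a characteristic through $w$. Put
$$w''=(y',g(y')),\qquad\delta=|t'-g(y')|^{1/2},\qquad\rho=|y'-y|+\delta.$$
Assume that $\rho\le h_0/(16A)$. By Lemma \ref{chardist}, it suffices to show that $|F(w')-F(w)|\sim\rho$. Choose $k$ with $h_{k+1}<\rho\le h_k$, and let $R=R_k(w'')$.

We first move from $w$ to $w''$ along $g$. By \eqref{phik} and \eqref{Ha}, $|DF_j-v_j|\le K\beta_j$ for all $j$, and $|Dv_k|\lesssim\beta_k/\ell_k$. Since $\rho\le\ell_k$ and $\beta_k\le\eta^2$,
$$F_k(w'')-F_k(w)=(y'-y)v_k(w'')+O(\eta^2\rho).$$
By \eqref{Hc}, $|D(F_j-F_{j-1})|\lesssim\eta^2$. So the terms with $j>k$ contribute at most a constant times
$$\sum_{j>k}\min\{\eta^2\rho,h_j\}\le\sum_{j>k}\eta\sqrt{\rho h_j}\lesssim\eta\rho.$$
Therefore
\begin{equation}\label{hor}
F(w'')-F(w)=|v_k(w'')|\,(y'-y)\,Re_0+O(\eta\rho).
\end{equation}

Next we move vertically from $w''$ to $w'$. Write $[H]=H(w')-H(w'')$ for any map $H$. Then
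$$[F]-R[U]=\sum_{j\ge1}\big(R_{j-1}(w'')-R\big)[\Delta_j]+\sum_{j\ge1}[R_{j-1}]\,\Delta_j(w')+\sum_{j\ge1}[E_j].$$
By \eqref{Delta}, \eqref{phik}, \eqref{Hc} and \eqref{DR}, the three sums are bounded by constant multiples of
$$\sum_j\eta^2(|j-k|+1)A^{-|j-k|}\rho,\qquad\sum_j\min\Big\{h_j,\frac{\eta\rho^2}{h_j}\Big\},\qquad\sum_j\min\Big\{\eta h_j,\frac{\rho^2}{h_j}\Big\}$$
respectively. Each of these is $O(\sqrt\eta\,\rho)$. Together with \eqref{hor}, this yields
$$F(w')-F(w)=R\big(|v_k(w'')|\,(y'-y)\,e_0+[U]\big)+O(\sqrt\eta\,\rho).$$

Here $[U]\perp e_0$ and $\frac12\le|v_k|\le\frac32$. By \eqref{Ulower} and \eqref{Delta},
$$\delta\lesssim|[U]|\lesssim\sum_j\min\{h_j,\delta^2/h_j\}\lesssim\delta.$$
So the main term has norm comparable to $\rho$, with constants independent of $\eta$. Fixing $\eta$ small enough, we get $|F(w')-F(w)|\sim\rho$. The map $F\circ\Phi^{-1}$ proves Theorem \ref{graph}. \qed

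\section{Necessity of the square Dini condition}\label{sec:sharp}

By Lemma \ref{glue}, the following proposition gives the implication (iii)$\Rightarrow$(i) in Theorem \ref{main}. The notation of this section is independent of that of Sections \ref{sec:snow} and \ref{sec:proof}.

\begin{proposition}\label{counter}
If a modulus $\omega$ fails \eqref{dini}, then some $C^{1,\omega}_H$ surface contains a compact set which does not embed into $\ell_2$.
\end{proposition}

Replacing $\omega$ by $\min\{\omega,1\}$, we may assume that $\omega\le1$. Let $N\ge2^6$ be a large power of $2$ and let $m_0$ be a large integer. Both are absolute.

\subsection{Choice of scales}
For $m\ge m_0$, the set
$$I_m=\{k\ge1:2^{-m}\le\omega(N^{-k})<2^{1-m}\}$$
consists of finitely many consecutive integers. The failure of \eqref{dini} means that $\sum4^{-m}|I_m|=\infty$. Let $I_m'$ be $I_m$ with its first $m$ and last $m$ elements removed, and let $a_m=\min\{1,4^{-m}|I_m'|\}$. Then $\sum a_m=\infty$. Put
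$$n_m=\Big\lfloor\frac{4^ma_m}{m_0+a_{m_0}+\dots+a_m}\Big\rfloor.$$
By the Abel--Dini theorem and an integral comparison,
\begin{equation}\label{nm}
\sum_m4^{-m}n_m=\infty,\qquad\sum_m(4^{-m}n_m)^2\le\frac1{m_0}.
\end{equation}

Retain $n_m$ elements $k$ of each $I_m'$, and list the corresponding numbers $N^{-k}$ as $h_1>h_2>\cdots$. Let $\mathcal J_m$ be the block of indices $j$ coming from $I_m'$. For $j\in\mathcal J_m$ put $\beta_j=2^{-m}$ and $\ell_j=h_j/\beta_j$. The numbers $\ell_j\le1$ are powers of $2$. The removal of the first and last $m$ elements ensures, respectively, that
\begin{equation}\label{seq}
\ell_{j+1}\le\ell_j/N\qquad\text{and}\qquad\beta_j\le\omega(\beta_j^6h_j)\le\omega(h_j).
\end{equation}
Also $\sum\beta_j^2=\infty$, while $\sum\beta_j^4<\infty$ because $n_m\le4^m$.

\subsection{A family of horizontal curves}
Divide $[0,1]$ into intervals of length $\ell_j$. Call one of them \emph{active} if, at all of its points,
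$$h_i^2\sin^4(\pi y/\ell_i)\ge4^{j-i}h_j^2\qquad\text{for all }i<j.$$
The intervals on which this fails for a given $i$ have total length $\lesssim(2/N)^{(j-i)/2}$. So for large $N$, the active intervals have total length at least $\frac9{10}$.

Let $b_j(y)=h_j^2\sin^4(\pi y/\ell_j)$ on the active intervals, and $b_j=0$ elsewhere. Then $b_j$ is $C^3$, both $b_j'$ and $b_j''$ vanish wherever $b_j$ does, and
\begin{gather}
0\le b_j\le h_j^2,\qquad|b_j'|\lesssim\beta_j\sqrt{b_j},\qquad|b_j''|\lesssim\beta_j^2,\qquad|b_j'''|\lesssim1/\ell_j,\label{bj}\\
b_j(y)\le4^{i-j}b_i(y)\qquad\text{if }i<j\text{ and }b_i(y)>0.\label{dom}
\end{gather}

Equip $\Omega=[0,1]\times\{-1,1\}^{\mathbb N}$ with the uniform product probability measure $\mathbb P$. Define
$$g(y,\xi)=\sum_j\xi_jb_j(y),\qquad\Lambda(y,\xi)=(0,y,g(y,\xi))\cdot(g'(y,\xi),0,0),$$
where primes on functions denote derivatives in $y$. The series $g''=\sum\xi_jb_j''$ converges in $L^2(\Omega)$. For almost every $\xi$, the curve $\Lambda(\cdot,\xi)$ is therefore absolutely continuous. It is horizontal, with speed $\sqrt{1+(g'')^2}$.

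Let $E\subset\Omega$ be the set of $(y,\xi)$ such that:
\begin{enumerate}
\item[(a)] $\sin^4(\pi y/\ell_j)\ge\beta_j^{12}$ for all $j$;
\item[(b)] for every $m$, all initial partial sums of $\sum_{j\in\mathcal J_m}\xi_jb_j''(y)$ have absolute value at most $2^{-m}$.
\end{enumerate}
Condition (a) fails with probability $\lesssim\sum n_m8^{-m}\lesssim2^{-m_0}$. By the inequalities of Doob and Khintchine in $L^4$, condition (b) fails for a given $m$ with probability
$$\lesssim2^{4m}(n_m16^{-m})^2=(4^{-m}n_m)^2.$$
By \eqref{nm}, $\mathbb P(E)\ge\frac9{10}$ if $m_0$ is large. On $E$ the series for $g''$ converges, and
\begin{equation}\label{tail}
\Big|\sum_{j\ge k}\xi_jb_j''(y)\Big|\le3\beta_k\qquad\text{for all }k\ge1.
\end{equation}

\begin{lemma}\label{jets}
Let $(y,\xi),(\tilde y,\tilde\xi)\in E$, and let $r>0$ satisfy $d(\Lambda(y,\xi),\Lambda(\tilde y,\tilde\xi))\le r$. Then
\begin{gather*}
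|g''(\tilde y,\tilde\xi)-g''(y,\xi)|\lesssim\omega(r),\\
|g'(\tilde y,\tilde\xi)-g'(y,\xi)-g''(y,\xi)(\tilde y-y)|\lesssim r\,\omega(r).
\end{gather*}
\end{lemma}

\begin{proof}
Choose $k\ge0$ with $h_{k+1}\le r<h_k$, where $h_0=\infty$, and let $g_k=\sum_{j\le k}\xi_jb_j$. By \eqref{seq}, \eqref{bj} and \eqref{tail}, on $E$ we have
\begin{equation}\label{trunc}
|g-g_k|\lesssim r^2,\qquad|g'-g_k'|\lesssim r\,\omega(r),\qquad|g''-g_k''|\lesssim\omega(r).
\end{equation}
If $k=0$, the lemma follows from \eqref{trunc} and $|\tilde y-y|\le r$. If $k\ge1$, then everywhere in $\Omega$,
\begin{equation}\label{third}
|g_k'''|\lesssim1/\ell_k\le\omega(h_k)/h_k\le\omega(r)/r.
\end{equation}
Put $f=g_k(\cdot,\tilde\xi)-g_k(\cdot,\xi)$. By \eqref{trunc}, \eqref{third} and Taylor's formula for $g_k(\cdot,\xi)$, it suffices to prove that
\begin{equation}\label{goal}
|f'(\tilde y)|\lesssim r\,\omega(r),\qquad|f''(\tilde y)|\lesssim\omega(r).
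\end{equation}

As in \eqref{dist}, the hypothesis gives $|g(\tilde y,\tilde\xi)-g(y,\xi)-g'(y,\xi)(\tilde y-y)|\lesssim r^2$. Since $|g''(y,\xi)|\le3$, the same Taylor expansion shows that $|f(\tilde y)|\lesssim r^2$.

Let $\mathcal I$ be the set of $j\le k$ with $\xi_j\ne\tilde\xi_j$ and $b_j(\tilde y)>0$. Only these indices contribute to $f$, $f'$ and $f''$ at $\tilde y$. We may assume that $\mathcal I$ is nonempty, with least element $i$. By \eqref{dom}, $|f(\tilde y)|\ge b_i(\tilde y)$. Together with (a) and \eqref{dom}, this gives
$$\beta_j^6h_j\le\sqrt{b_j(\tilde y)}\lesssim2^{i-j}r\qquad\text{for }j\in\mathcal I.$$
Hence $\beta_j\lesssim(r/h_j)^{1/6}$ for $j\in\mathcal I$, and also $\beta_j\lesssim\omega(r)$ by \eqref{seq}. Using \eqref{bj}, we conclude that
$$|f'(\tilde y)|\lesssim\sum_{j\in\mathcal I}2^{i-j}r\,\omega(r),\qquad|f''(\tilde y)|\lesssim\sum_{j\in\mathcal I}\beta_j^2\lesssim\omega(r)\sum_{j\le k}(r/h_j)^{1/6}.$$
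Both sums are dominated by geometric series, and \eqref{goal} follows.
\end{proof}

Let $K$ be the closure of $\Lambda(E)$. By Lemma \ref{jets}, the field $a(\Lambda(y,\xi))=(1,-g''(y,\xi))$ is well defined on $\Lambda(E)$. It extends continuously to $K$ and satisfies the hypotheses of Lemma \ref{whitney}. If $u$ is the function given by that lemma, then $K$ is a compact subset of the $C^{1,\omega}_H$ surface
$$S=\{u=0\}\cap\{Xu>0\}.$$

\subsection{Non-embeddability}
The last step is a martingale version of the classical argument for Laakso spaces \cite{La,LP}.

\begin{proof}[Proof of Proposition \ref{counter}]
Suppose that $F:K\to\ell_2$ is Lipschitz and satisfies $|F(p)-F(q)|\ge d(p,q)$. A Banach space valued Lipschitz map on a doubling subset of a metric space has a Lipschitz extension to the whole space \cite{LN}. So we may assume that $F$ is Lipschitz on $\He$. Let $H=F\circ\Lambda$. For almost every $\xi$, the map $H(\cdot,\xi)$ is absolutely continuous, and $\partial_yH\in L^2(\Omega;\ell_2)$ because $g''\in L^2(\Omega)$.

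Consider the martingale differences
$$H_j=\mathbb E[H\mid y,\xi_1,\dots,\xi_j]-\mathbb E[H\mid y,\xi_1,\dots,\xi_{j-1}].$$
The maps $\partial_yH_j$ are the martingale differences of $\partial_yH$. So the numbers $\alpha_j=\|\partial_yH_j\|_{L^2}$ are square summable. When $y\in\ell_j\Z$, the point $\Lambda(y,\xi)$ does not depend on $\xi_j$, and hence $H_j(y,\xi)=0$. Poincar\'e's inequality on intervals of length $\ell_j$ gives $\|H_j\|_{L^2}\le\ell_j\alpha_j$.

Let $\iota_j:\Omega\to\Omega$ change the sign of $\xi_j$. By \eqref{seq},
$$\frac{\|H-H\circ\iota_j\|_{L^2}}{\ell_j}\le\frac2{\ell_j}\sum_{i\ge j}\|H_i\|_{L^2}\le2\sum_{i\ge j}N^{j-i}\alpha_i.$$
By Young's inequality, the left side is square summable in $j$.

On the other hand, $b_j\ge h_j^2/4$ with probability at least $\frac12-\frac1{10}$. So the event
$$E\cap\iota_j(E)\cap\{b_j\ge h_j^2/4\}$$
has probability at least $\frac15$. On this event, $\Lambda$ and $\Lambda\circ\iota_j$ are points of $K$ at distance at least $2\sqrt{2b_j}\ge h_j$. Therefore
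$$\frac{\|H-H\circ\iota_j\|_{L^2}^2}{\ell_j^2}\ge\frac{h_j^2}{5\ell_j^2}=\frac{\beta_j^2}5.$$
This contradicts $\sum\beta_j^2=\infty$.
\end{proof}

\begin{thebibliography}{FSSC2}

\bibitem[As]{As} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France \textbf{111} (1983).

\bibitem[BV]{BV} F. Bigolin and D. Vittone, \emph{Some remarks about parametrizations of intrinsic regular surfaces in the Heisenberg group}, Publ. Mat. \textbf{54} (2010).

\bibitem[CFO]{CFO} V. Chousionis, K. F\"assler and T. Orponen, \emph{Boundedness of singular integrals on $C^{1,\alpha}$ intrinsic graphs in the Heisenberg group}, Adv. Math. \textbf{354} (2019).

\bibitem[CLVZ]{CLVZ} V. Chousionis, S. Li, V. Vellis and S. Zimmerman, \emph{Bi-Lipschitz embeddings of Heisenberg submanifolds into Euclidean spaces}, Ann. Acad. Sci. Fenn. Math. \textbf{45} (2020); arXiv:1812.07612.

\bibitem[CLZ]{CLZ} V. Chousionis, S. Li and L. Zhang, \emph{Singular integrals on $C^{1,\alpha}$ intrinsic graphs in step 2 Carnot groups}, arXiv preprint (2025).

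\bibitem[CP]{CP} D. R. Cole and S. D. Pauls, \emph{$C^1$ hypersurfaces of the Heisenberg group are $N$-rectifiable}, Houston J. Math. \textbf{32} (2006).

\bibitem[DT1]{DT1} G. David and T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. \textbf{315} (1999).

\bibitem[DT2]{DT2} G. David and T. Toro, \emph{Reifenberg parameterizations for sets with holes}, Mem. Amer. Math. Soc. \textbf{215} (2012).

\bibitem[DFO]{DFO} D. Di Donato, K. F\"assler and T. Orponen, \emph{Metric rectifiability of $\He$-regular surfaces with H\"older continuous horizontal normal}, Int. Math. Res. Not. (2022); arXiv:1906.10215.

\bibitem[FSSC]{FSSC} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Rectifiability and perimeter in the Heisenberg group}, Math. Ann. \textbf{321} (2001).

\bibitem[FSSC2]{FSSC2} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Intrinsic Lipschitz graphs in Heisenberg groups}, J. Nonlinear Convex Anal. \textbf{7} (2006).

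\bibitem[Ga]{Ga} C. Gartland, \emph{Estimates on the Markov convexity of Carnot groups and quantitative nonembeddability}, arXiv:1909.12399.

\bibitem[KSC]{KSC} B. Kirchheim and F. Serra Cassano, \emph{Rectifiability and parameterization of intrinsic regular surfaces in the Heisenberg group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{3} (2004).

\bibitem[La]{La} T. J. Laakso, \emph{Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$}, Bull. London Math. Soc. \textbf{34} (2002).

\bibitem[LP]{LP} U. Lang and C. Plaut, \emph{Bilipschitz embeddings of metric spaces into space forms}, Geom. Dedicata \textbf{87} (2001).

\bibitem[LN]{LN} J. R. Lee and A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. \textbf{160} (2005).

\bibitem[Li]{Li} S. Li, \emph{Markov convexity and nonembeddability of the Heisenberg group}, Ann. Inst. Fourier \textbf{66} (2016); arXiv:1404.6751.

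\bibitem[MM]{MM} V. Magnani and J. Mirmina, \emph{Unrectifiable surfaces with intrinsic regularity in Carnot groups}, arXiv:2610.15851.

\bibitem[NY]{NY} A. Naor and R. Young, \emph{Foliated corona decompositions}, Acta Math. \textbf{229} (2022).

\bibitem[Na]{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) \textbf{60} (1954).

\bibitem[OA]{OA} OpenAI, \emph{A doubling Hilbert subset with no finite-dimensional bi-Lipschitz embedding}, preprint (2026), github.com/openai/math.

\bibitem[Se]{Se} S. Semmes, \emph{On the nonexistence of bilipschitz parameterizations and geometric problems about $A_\infty$-weights}, Rev. Mat. Iberoam. \textbf{12} (1996).

\bibitem[Sm]{Sm} S. Smale, \emph{Regular curves on Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{87} (1958).

\bibitem[Ta]{Ta} T. Tao, \emph{Embedding the Heisenberg group into a bounded-dimensional Euclidean space with optimal distortion}, Rev. Mat. Iberoam. \textbf{37} (2021).

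\bibitem[To]{To} T. Toro, \emph{Geometric conditions and existence of bi-Lipschitz parameterizations}, Duke Math. J. \textbf{77} (1995).

\end{thebibliography}
\end{document}
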